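\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*),font=\rm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Postcritically-finite endomorphisms]{Spectral decomposition and Julia sets of postcritically-finite endomorphisms}
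\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a spectral decomposition theorem for every postcritically-finite endomorphism of $\PP^k$, and we describe all of its Julia sets $J_1,\dots,J_k$. This settles two problems of Ji and, for these maps, answers questions of Forn\ae ss and Sibony on the non-wandering set.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This article determines the non-wandering set and all the Julia sets of a postcritically-finite endomorphism of complex projective space. The dimension is arbitrary, and so are the singularities of the postcritical set.

\begin{thmx}[Spectral decomposition]\label{tA}
Let $f$ be a postcritically-finite endomorphism of $\PP^k$. There is a finite family $\cV$ of irreducible algebraic sets, containing $\PP^k$ and permuted by $f$, with the following properties. Fix $p\ge1$ such that $f^p(V)=V$ for all $V\in\cV$, and put $\cB(V)=\{x:\dist(f^{pn}(x),V)\to0\}$.
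\begin{enumerate}
\item Each $V\in\cV$ is superattracting: $\dist(f^{pn}(x),V)\le C\dist(x,V)^2$ on $\PP^k$ for some $n$ and $C$.
\item The support $J(V)$ of the equilibrium measure of $f^p|_V$ is
\[
J(V)=V\smallsetminus\bigcup\{\cB(W):W\in\cV,\ W\subsetneq V\},
\]
and $f^p|_V$ is expanding along $J(V)$.
\item The sets $J(V)$ are pairwise disjoint, and every orbit of $f^p$ converges to one of them.
\item Their union is the non-wandering set of $f$, and also the closure of the set of periodic points.
\end{enumerate}
\end{thmx}

Throughout, $f$ is holomorphic of algebraic degree $d\ge2$. It is \emph{postcritically-finite} (PCF) if $P_f=\bigcup_{n\ge1}f^n(C_f)$ is algebraic, where $C_f$ is the critical set. If $T$ is the Green current, then the equilibrium measure of $V$ is $T^{\dim V}\wedge[V]$. \emph{Expanding along $J(V)$} means that $J(V)$ has a finite cover by open subsets of $V$ such that the components of their preimages under $(f^p|_V)^n$ have diameters tending uniformly to $0$.

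The \emph{Julia sets} of $f$ are $J_q=\supp T^q$ for $1\le q\le k$. We also put $J_0=\PP^k$ and $J_{k+1}=\emptyset$. A \emph{Fatou germ} at $x$ is the germ of a local analytic set through $x$ on which the restrictions of the iterates of $f$ are equicontinuous.

\begin{thmx}[Julia sets]\label{tB}
Let $f$, $\cV$, and $p$ be as in Theorem~\ref{tA}. For every $x\in\PP^k$ and $0\le q\le k$, the following are equivalent:
\begin{enumerate}
\item $x\in J_q\smallsetminus J_{q+1}$.
\item The $f^p$-orbit of $x$ converges to $J(V)$ for some $V\in\cV$ of dimension $q$.
\item The largest dimension of a Fatou germ at $x$ is $k-q$.
\end{enumerate}
\end{thmx}

\medskip\noindent{\bf The structure of Julia sets.}
The set $J_1$ is the complement of the Fatou set, and $J_k$ supports the measure of maximal entropy; see \cite{DS10}. A basic problem is to understand what lies between them. One hopes that $J_q\smallsetminus J_{q+1}$ is filled by Fatou germs of codimension $q$. For general endomorphisms, Dujardin \cite{Du12} proved an infinitesimal version of this at almost every point.

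For PCF maps of $\PP^2$, de~Th\'elin \cite{dT05} proved that $T$ is laminar outside $J_2$. Ji \cite[Theorem~1.1]{Ji20} then showed that each point of $J_1\smallsetminus J_2$ is attracted to a cycle of curves containing a critical curve, and that no Fatou disc meets $J_2$. Both of his statements exempt the stable manifolds of \emph{sporadic super-saddle cycles}. These are the cycles that have one zero and one repelling multiplier but lie on no such cycle of curves. His paper is the closest antecedent of ours, and it leaves two problems open \cite[Sections~1.3 and~6]{Ji20}:
\begin{quote}
\emph{Can a PCF map of $\PP^2$ have a sporadic super-saddle cycle? Does the description of the Julia sets extend to higher dimensions?}
\end{quote}
Theorems~\ref{tA} and~\ref{tB} answer the second question. Ji excluded sporadic cycles when the branches of $P_f$ are smooth and transverse. The next theorem excludes them always. In it, $\kappa(V)$ is the local index of $f$ at a generic point of a periodic variety $V$, averaged geometrically over the cycle; see \eqref{e:kappa}.

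\begin{thmx}[Cores]\label{tC}
Let $a$ be a periodic point of a PCF endomorphism of $\PP^k$. Among the periodic irreducible algebraic sets $W\ni a$ with $\kappa(W)=\kappa(\{a\})$ there is one, $V(a)$, that contains all the others. It is smooth at $a$, and $T_aV(a)$ is the sum of the generalized eigenspaces of the non-zero multipliers. In particular, PCF maps of $\PP^2$ have no sporadic super-saddle cycles.
\end{thmx}

We call $V(a)$ the \emph{core} of $a$. The family $\cV$ is the family of all cores.

Forn\ae ss and Sibony \cite{FS01} asked four questions about the non-wandering set $\Omega(f)$ on $\PP^2$; see \cite[Section~1.4]{Ji20}. Is it the closure of the periodic points and Siegel varieties? Is the closure of the repelling points open in it? Is $J_2$ open in it? What is $\Omega(f)\smallsetminus J_2$? Theorem~\ref{tA} answers all four for PCF maps in every dimension. For the second, note that the core of a repelling point is $\PP^k$, so the point lies in $J_k$ (Lemma~\ref{l:partition}); repelling points are dense in $J_k$ by \cite{BD99}.

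\begin{corx}\label{cD}
For a PCF endomorphism $f$ of $\PP^k$, the following are equivalent:
\begin{enumerate}
\item No critical point is periodic.
\item The local indices of the iterates of $f$ are uniformly bounded.
\item $f$ is expanding along all of $\PP^k$.
\item $J_k=\PP^k$.
\item Every Fatou germ is a point.
\end{enumerate}
\end{corx}

\medskip\noindent{\bf Other work on PCF endomorphisms.}
Forn\ae ss and Sibony \cite{FS94}, Ueda \cite{Ue98}, and Rong \cite{Ro08} described the Fatou set on $\PP^2$, and \cite{FS94} shows that invariant critical curves attract. Jonsson \cite{Jo98}, for $k=2$, and Ueda, in general, proved that $J_k=\PP^k$ for strictly critically finite maps; see \cite[Section~1.1]{Ji20}. Astorg \cite{As20} treated higher dimensions under transversality assumptions.

Three recent papers need no such assumptions. Dupuy, Levy, Tucker, and Wang \cite{DLTW26} prove that PCF maps are ``PCF all the way down''. Sun and Zhao \cite{SZ26} construct an algebraic core tangent to the non-zero eigendirections of a periodic point, and they study the Fatou set. Le \cite{Le26} proves that every multiplier is zero or repelling.

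We borrow the word \emph{core} from Sun and Zhao, to whom the algebraicity in Theorem~\ref{tC} should be credited. Proposition~\ref{p:regular} is a form of the theorem of \cite{DLTW26}. We prove both in the form that we need, so our arguments do not depend on these three papers. We claim no priority for the case $q=0$ of Theorem~\ref{tB}, which describes the Fatou set. To our knowledge, the equality of indices in Theorem~\ref{tC} and the global description of the dynamics on $J_1$ are new.

\medskip\noindent{\bf From flowers to conical points.}
Our strategy comes from the rigidity theorem of Li, Pankka, and Zheng \cite{LPZ25} for uniformly quasiregular Thurston-type maps. There, one cell decomposition adapted to the postcritical set controls the branching of all iterates, through open stars called \emph{flowers}. Unbounded local index then forces periodic branching. Without periodic branching the map has \emph{finite forward index}. This makes every point \emph{conical}: small neighborhoods reach a definite size under a compact family of rescaled iterates.

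On $\PP^k$ periodic branching does occur, so we apply this scheme relative to each core:
\[
\text{flowers}\ \Longrightarrow\ \text{cores attract}\ \Longrightarrow\ \text{relative finite forward index}\ \Longrightarrow\ \text{conical points}.
\]
Flowers show that the index at a periodic point equals the generic index on its core. It follows that cores attract. On a core $V$, the index of $f^n$ is then $O(\kappa(V)^n)$ until the orbit enters a smaller core. This gives compactness for the rescaled iterates on $V$ and on all small translates of $V$. Compactness on $V$ yields Theorem~\ref{tA}, and compactness on the translates yields Theorem~\ref{tB}.

\medskip\noindent{\bf Organization of the article.}
Section~\ref{s:prelim} recalls local indices, Fatou maps, and equilibrium measures. Section~\ref{s:flowers} introduces flowers and applies them to periodic varieties. Section~\ref{s:cores} constructs the cores and shows that they attract. Section~\ref{s:exp} establishes expansion on each core. Section~\ref{s:julia} identifies the Julia sets and assembles the main proofs. Standard facts of analytic geometry are stated in the appendix.

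\medskip\noindent{\bf Notation.}
From now on $f$ is PCF; so are its iterates. A \emph{variety} is an irreducible algebraic subset of $\PP^k$. It is \emph{invariant} if $f(V)=V$, and \emph{periodic} if it is invariant under an iterate. A \emph{disc} is a holomorphic map defined on the unit disc $\D$. We write $\omega$ for the Fubini--Study form of mass one, $[w]$ for the class of $w\in\C^{k+1}\smallsetminus\{0\}$, and $L(x)$ for the set of subsequential limits of the orbit of $x$. Distances are chordal, and convergence of maps is locally uniform.

\section{Preliminaries}\label{s:prelim}

\subsection{Local index}
The iterates of $f$ are finite and open. Let $i(x,f^n)$ be the local topological degree of $f^n$ at $x$, and let $N_n(z)=\card f^{-n}(z)$. The index is multiplicative along orbits. The sets $\{i(\cdot,f^n)\ge c\}$ and $\{N_n\le c\}$ are algebraic.

Every point $x$ has arbitrarily small coordinate neighborhoods $O$ that $f^n$ maps properly onto a ball with degree $m=i(x,f^n)$. The \emph{barycenter}
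\begin{equation}\label{e:bary}
\beta(z)=\frac1m\sum_{x'\in O\cap f^{-n}(z)}i(x',f^n)\,x'
\end{equation}
is holomorphic on that ball, by Riemann's extension theorem.

For a variety $V$ with $f^p(V)=V$, put
\begin{equation}\label{e:kappa}
\kappa(V)=\Bigl(\min_{x\in V}i(x,f^p)\Bigr)^{1/p},
\end{equation}
and write $\kappa(a)=\kappa(\{a\})$. The minimum is attained on a Zariski open subset of $V$. Hence $\kappa(V)$ does not depend on $p$, and $\kappa(f(V))=\kappa(V)$. Such growth rates are studied for general maps in \cite{Di09}.

\begin{lemma}\label{l:eventual}
If $E$ is algebraic and $f(E)\subseteq E$, then some $f^m(E)$ is a finite union of periodic varieties.
\end{lemma}
\begin{proof}
The decreasing sequence of algebraic sets $f^m(E)$ stabilizes. The limit is mapped onto itself, so its irreducible components are permuted.
\end{proof}

\subsection{Fatou maps}
Let $F$ be a homogeneous lift of $f$ to $\C^{k+1}$, and let $G=\lim d^{-n}\log|F^n|$. Off the origin, $G$ is continuous and $G-\log|\cdot|$ is bounded. Moreover, $G\circ F=dG$ and $G(cw)=G(w)+\log|c|$. Thus $H=\{G=0\}$ is compact, is mapped into itself by $F$, and meets each complex line through $0$ in a circle.

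A holomorphic map $\varphi$ from a reduced complex space to $\PP^k$ is \emph{Fatou} if $(f^n\circ\varphi)$ is a normal family. The next lemma is due to Ueda \cite{Ue98}; see also \cite[Theorem~2.2 and Lemma~2.7]{Ji20}.

\begin{lemma}\label{l:ueda}
\begin{enumerate}
\item A holomorphic map $\varphi$ is Fatou if and only if it has local holomorphic lifts with values in $H$. In that case, all limits of $(f^n\circ\varphi)$ are Fatou.
\item Let $\varphi_l$ and $\psi_l$ be holomorphic maps from a ball to $\PP^k$ with $f^{n_l}\circ\psi_l=\varphi_l$. If $(\varphi_l)$ converges, then $(\psi_l)$ is normal. If also $n_l\to\infty$, then its limits are Fatou.
\end{enumerate}
\end{lemma}

Since $\varphi_l$ varies in (ii), we recall the argument. Locally, choose convergent lifts $\tilde\varphi_l$. After multiplication by a root of a non-vanishing function, a lift $\tilde\psi_l$ satisfies $F^{n_l}\circ\tilde\psi_l=\tilde\varphi_l$. Then $G\circ\tilde\psi_l=d^{-n_l}G\circ\tilde\varphi_l$, and Montel's theorem applies.

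\subsection{Equilibrium measures}
We use the following facts from \cite{DS10} and \cite[Chapter~III]{De}. The current $T$ has continuous local potentials and $f^*T=dT$. Also $d^{-qn}(f^n)^*\omega^q\to T^q$ and $f^{-1}(J_q)=J_q$.

For an invariant variety $V$ of dimension $q$, put $\mu_V=T^q\wedge[V]$ and $J(V)=\supp\mu_V$. This measure is finite, non-zero, and invariant. It gives no mass to analytic sets of smaller dimension. If $f$ is injective on a Borel set $E\subseteq V$, then $\mu_V(f(E))=d^q\mu_V(E)$.

\section{Flowers and periodic varieties}\label{s:flowers}

In this section, a single triangulation is used to control the branching of all iterates over a periodic variety. We then find periodic orbits in general position and exclude recurrent discs.

\subsection{Pullbacks of flowers}
View $\PP^k$ as a compact real algebraic set. Fix a finite semialgebraic triangulation in which $P_f$ is a subcomplex \cite[Theorem~9.2.1]{BCR98}. The \emph{flower} $\cF(z)$ is the union of the open simplices whose closures contain $z$. It is a connected open neighborhood of $z$, and it depends only on the open simplex containing $z$. After subdivision, each flower is relatively compact in an affine chart.

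The next lemma plays the role of the invariance of flowers in \cite[Subsection~3.1]{LPZ25}. In the holomorphic setting, its first assertion goes back to Ueda \cite[Lemmas~3.7 and~3.8]{Ue98}.

\begin{lemma}\label{l:flower}
Each component $\widetilde U$ of $f^{-n}(\cF(z))$ contains exactly one point $x_0$ of $f^{-n}(z)$. Hence $f^n\colon\widetilde U\to\cF(z)$ has degree $i(x_0,f^n)$. Moreover, there is a holomorphic map $\sigma\colon\widetilde U\to\C^{k+1}\smallsetminus\{0\}$ with
\begin{equation}\label{e:section}
[\sigma(x)]=x\quad\text{and}\quad|G\circ\sigma|\le C_0d^{-n},
\end{equation}
where $C_0$ is independent of $z$, $n$, and $\widetilde U$.
\end{lemma}
\begin{proof}
Let $\pi\colon Y\to\cF(z)$ be a proper finite holomorphic map from a connected $k$-manifold, with no critical values outside $P_f$. We show that $\pi^{-1}(z)$ is one point.

Let $h_\tau$, $0\le\tau\le1$, be the contraction of $\cF(z)$ to $z$ that is affine in each simplex, with $h_1=\id$ and $h_0\equiv z$. For $\tau>0$ it preserves each open simplex, and hence $\cF(z)\smallsetminus P_f$. Given $y\in Y\smallsetminus\pi^{-1}(P_f)$, lift the path $\tau\mapsto h_\tau(\pi(y))$, $0<\tau\le1$, so that it equals $y$ at $\tau=1$. As $\tau\to0$, the lift converges to a point $\rho(y)$ of the finite set $\pi^{-1}(z)$.

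The map $\rho$ is locally constant, because $h_\tau\to z$ uniformly and lifts depend continuously on $y$. Its domain is connected, so $\rho$ is constant. If $y$ is close to a point $y_0\in\pi^{-1}(z)$, then the whole path stays close to $z$, and $\rho(y)=y_0$. Thus $\pi^{-1}(z)$ is one point.

Taking $Y=\widetilde U$ gives the first assertion. Next, let $s$ be the standard section of $w\mapsto[w]$ over an affine chart containing $\overline{\cF(z)}$. The set
\[
\{w:[w]\in\widetilde U,\ F^n(w)=s(f^n([w]))\}
\]
is a finite unbranched covering of $\widetilde U$. Each of its components has only one point over $z$, and so is the image of a section $\sigma$. We have $G\circ\sigma=d^{-n}G\circ s\circ f^n$. As there are finitely many flowers, \eqref{e:section} follows.
\end{proof}

\subsection{The regular part of a periodic variety}
For a variety $V$, let $V^\circ$ be the set of smooth points of $V$ at which every $N_n|_V$ takes its maximal value. Put $\Sigma_V=V\smallsetminus V^\circ$.

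\begin{prop}\label{p:regular}
The set $\Sigma_V$ is a proper algebraic subset of $V$. If $f^n(V)=V$, then $f^n(\Sigma_V)\subseteq\Sigma_V$, and
\[
f^n\colon V\cap f^{-n}(V^\circ)\to V^\circ
\]
is an unbranched covering of manifolds, on whose domain $i(\cdot,f^n)=\kappa(V)^n$.
\end{prop}
\begin{proof}
By Lemma~\ref{l:flower}, $N_m(z)$ is the number of components of $f^{-m}(\cF(z))$. It is therefore constant on each open simplex. So only finitely many distinct sets occur among the algebraic sets $\{N_m\le c\}$, as $m$ and $c$ vary. This proves the first assertion.

Let $z\in V^\circ$, and choose disjoint neighborhoods as in \eqref{e:bary} of the points $x_1,\dots,x_\nu$ of $f^{-n}(z)$. A point $z'\in V$ near $z$ also has $\nu$ preimages, so it has exactly one in each neighborhood. That preimage is the barycenter $\beta_j(z')$, and its index is $i(x_j,f^n)$. Thus, near $x_j$, the set $f^{-n}(V)$ is a manifold mapped biholomorphically to $V$.

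If $x_j\in V$, then $V$ coincides with this manifold near $x_j$, since $V\subseteq f^{-n}(V)$ and the dimensions agree. This gives the covering property. The index is constant on $V$ near $x_j$, so it takes its generic value there.

Finally, $N_{n+m}(z')=\sum_jN_m(\beta_j(z'))$. The sum is constant and its terms are lower semicontinuous, so each term is constant near $z$. If $x_j\in V$, then every $N_m|_V$ is constant near $x_j$, and hence $x_j\in V^\circ$.
\end{proof}

On a coordinate ball in $V^\circ$, all inverse branches of $f^n|_V$ are therefore defined. By Lemma~\ref{l:ueda}, they form a normal family as $n$ varies.

\subsection{Periodic orbits and recurrent discs}
The first lemma uses the counting of inverse branches due to Lyubich \cite{Ly83} and to Briend and Duval \cite{BD01}.

\begin{lemma}\label{l:periodic}
Let $V$ be an invariant variety, let $E\subsetneq V$ be algebraic, and let $O$ be an open set meeting $J(V)$. Then $O\cap V$ contains a periodic point whose cycle avoids $E$.
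\end{lemma}
\begin{proof}
We may assume $q=\dim V\ge1$. Choose coordinate balls $B_0\Subset B_1\Subset B_2$ in $O\cap V^\circ$ with $\mu_V(B_0)>0$. By Khintchine's recurrence theorem, $\mu_V(B_0\cap f^{-n}(B_0))$ is bounded away from $0$ for infinitely many $n$. Each inverse branch $\psi$ of $f^n|_V$ on $B_2$ has $\mu_V(\psi(B_0))=d^{-qn}\mu_V(B_0)$. So, for these $n$, at least $cd^{qn}$ branches satisfy $\psi(B_0)\cap B_0\ne\emptyset$, where $c>0$ is fixed. On the other hand,
\[
\sum_\psi\int_{B_2}\psi^*\omega\wedge\omega^{q-1}\le\int_V\omega\wedge(f^n)^*\omega^{q-1}=d^{(q-1)n}\deg V.
\]
By normality, a branch with $\diam\psi(B_1)\ge\epsilon$ contributes at least $c(\epsilon)>0$ to the sum. Take $\epsilon$ small and $n$ large. Then at least $cd^{qn}/2$ branches map $\overline{B_1}$ into $B_1$, and they have distinct fixed points.

The fixed points of $f^n$ form a finite set defined by forms of degree $d^n+1$. By B\'ezout's theorem, $O(d^{(q-1)n})$ of them lie in $E$. So only $O(nd^{(q-1)n})$ of them have a cycle meeting $E$.
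\end{proof}

The second lemma is related to the exclusion of rotation domains in \cite{Ue98,As20} and of rotation discs in \cite{Le26}. Here the disc need not be periodic.

\begin{lemma}\label{l:recurrent}
Let $V$ be an invariant variety, and let $\chi$ be a disc in $V$ that meets $V^\circ$. Suppose that there are discs $\chi_l$ in $V$ and integers $m_l\to\infty$ with $\chi_l\to\chi$ and $f^{m_l}\circ\chi_l\to\chi$. Then $\chi$ is constant.
\end{lemma}
\begin{proof}
A \emph{limit branch} on a ball in $V^\circ$ is a limit of inverse branches of $f^{n_l}|_V$ with $n_l\to\infty$. Limit branches are Fatou. They extend as limit branches to every larger ball in $V^\circ$, and those on a given ball form a compact family. Let $M$ be the set of $z\in V^\circ$ for which some limit branch $\psi$ fixes $z$ and $D\psi(z)$ has the eigenvalue $1$. By compactness, $M$ is closed in $V^\circ$.

Suppose that $\chi$ is not constant. Choose $\zeta$ with $\chi(\zeta)\in V^\circ$ and $\chi'(\zeta)\ne0$. Near $\zeta$ we have $\chi_l=\psi_l\circ f^{m_l}\circ\chi_l$ for suitable inverse branches $\psi_l$. A limit $\psi$ satisfies $\psi\circ\chi=\chi$ near $\zeta$. So $M\ne\emptyset$.

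We claim that each $z\in M$ is the center of a non-constant Fatou disc contained in $M$. Let $\psi$ be as in the definition of $M$. Compositions of inverse branches are inverse branches, so the germs $\psi^j$ at $z$ extend to limit branches on one ball. Choose $j_1<j_2<\cdots$ with $\psi^{j_s}\to h$ and $\psi^{j_{s+1}-j_s}\to\rho$. Then $h$ and $\rho$ are limit branches, and $\rho\circ h=h$ near $z$. Since $h(z)=z$ and $Dh(z)$ has the eigenvalue $1$, the image under $h$ of a small disc is an embedded Fatou disc centered at $z$. It is fixed pointwise by $\rho$, so it lies in $M$. This proves the claim.

Let $Q$ be a homogeneous polynomial vanishing on $\Sigma_V$ but not on all of $M$. The function $\log|Q(w)|+|w|^2$ attains a finite maximum on $\{w\in H:[w]\in M\}$, because $H$ is compact and $M$ is closed in $V^\circ$. By the claim and Lemma~\ref{l:ueda}(i), this set contains a non-constant disc centered at a point of maximum; we multiply the lift by a unimodular constant to center it there. Near the center, $\log|Q|$ is harmonic along the disc, while $|w|^2$ is subharmonic and not harmonic. This contradicts the maximum principle.
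\end{proof}

\section{Cores of periodic points}\label{s:cores}

This section establishes the main part of Theorem~\ref{tC}, in the following form. We then deduce that the cores are finite in number and superattracting.

\begin{theorem}\label{t:core}
Each periodic point $a$ lies on a periodic variety $V(a)$ such that
\begin{enumerate}
\item $V(a)$ is smooth at $a$, and $T_aV(a)$ is the sum of the generalized eigenspaces of the non-zero multipliers;
\item $\kappa(V(a))=\kappa(a)$;
\item $V(a)$ contains every periodic variety $W\ni a$ with $\kappa(W)=\kappa(a)$.
\end{enumerate}
\end{theorem}

Properties (ii) and (iii) determine $V(a)$. So cores do not change when $f$ is replaced by an iterate. Also $f(V(a))\subseteq V(f(a))$, with equality because the dimensions agree.

\subsection{The local index along a core}
\begin{proof}[Proof of Theorem~\ref{t:core}]
After passing to an iterate, we may assume that $f(a)=a$ and that, in affine coordinates $(u,y)\in\C^r\times\C^{k-r}$ centered at $a$,
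\[
f=(f_1,f_2)=(Au,0)+\text{terms of order at least }2,
\]
where $A$ is invertible. Put $m=i(a,f)$. We write $\fm$ for the maximal ideal at $a$.

\smallskip\emph{Step 1: an invariant algebraic graph.}
There is a formal series $\phi(u)$ of order at least $2$ with
$\phi(f_1(u,\phi(u)))=f_2(u,\phi(u))$. Indeed, the part of degree $j$ of this equation expresses $\phi_j(Au)$ in terms of $\phi_2,\dots,\phi_{j-1}$. With $\iota(u)=(u,\phi(u))$, we get $f\circ\iota=\iota\circ h$ for an invertible formal map $h$.

The polynomials $P$ with $P\circ\iota=0$ form a prime ideal $\fp$. It defines an invariant variety $V\ni a$ of dimension $q\ge r$. We show that $q=r$, using vector fields in the manner of \cite[Section~2]{As20}.

Choose polynomial vector fields $\xi_1,\dots,\xi_q$ that are tangent to $V$ and generically independent on it. After multiplying by a polynomial, we may assume that they vanish on $\Sigma_V$. Some $q\times q$ minor $Q$ of their coefficient matrix is not in $\fp$. Their trajectories for small complex time, starting in a compact neighborhood of $a$, form a compact family of discs. A trajectory starting in $V^\circ$ stays in $V^\circ$, so it lifts under $f^n|_V$ through each preimage of its center. By Lemma~\ref{l:ueda}(ii), the lifts have uniformly bounded derivatives at the center. Therefore
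\[
|Q(f^n(x))|\le C\,\bigl\|{\textstyle\bigwedge^q}Df^n(x)\bigr\|
\]
for $x\in V$ near $a$ with $f^n(x)\in V^\circ$. By continuity, this holds for all $x\in V$ near $a$.

Suppose that $q>r$. Then $\bigwedge^qDf(a)=0$, and the chain rule gives $Q\circ f^n=O(|x|^n)$ on $V$ near $a$. By Lemma~\ref{l:loj}(iii), $Q\circ f^n$ is integral over $\fm^n$ in $\cO_{V,a}$. The analytic ideal of $V$ is generated by $\fp$, so we may substitute $\iota$ in the equation of integral dependence. We find that $Q\circ f^n\circ\iota$ has order at least $n$. But $Q\circ f^n\circ\iota=Q\circ\iota\circ h^n$ has the same finite order as $Q\circ\iota$. This is impossible for large $n$.

Hence $q=r$. The components of $\phi$ are thus algebraic over $\C(u)$, and so they converge. Let $Z\subseteq V$ be the germ of the graph of $\phi$. It is Zariski dense in $V$, and $f|_Z$ is a local automorphism. Replace $y$ by $y-\phi(u)$, so that $Z=\{y=0\}$. Then $y\circ f=\Theta\,y$ for a holomorphic matrix $\Theta$ with $\Theta(a)=0$. Consequently,
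\begin{equation}\label{e:flat}
\text{the components of }y\circ f^n\text{ belong to }\fm^n.
\end{equation}

\smallskip\emph{Step 2: the index equals $m$ on $Z$.}
Suppose instead that $E=\{x\in Z:i(x,f)=m\}$ is a proper analytic germ in $Z$. For each $n$, choose a non-zero function germ on $Z$ that vanishes on $(f|_Z)^n(E)$. By Baire's theorem, there is $v\in\C^r\smallsetminus\{0\}$ at which none of their lowest-order homogeneous parts vanishes. Let $z(\tau)$ be the point of $Z$ with $u=\tau v$. For each $n$, we have $z(\tau)\notin(f|_Z)^n(E)$ for all small $\tau>0$.

The arc $z(\tau)$ is semialgebraic, so for small $\tau>0$ it lies in a single open simplex. By Lemma~\ref{l:loj}, there are $b>0$ and $\alpha\ge1$ such that
\begin{equation}\label{e:radius}
\cF(z(\tau))\text{ contains the ball of radius }\tau^b\text{ about }z(\tau)
\end{equation}
for small $\tau>0$, and $|f(x)|\ge c|x|^\alpha$ near $a$. Fix $n>\alpha b$, and let $\tau\to0$.

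The point $x=(f|_Z)^{-n}(z(\tau))$ is not in $E$, so its index is less than $m$. Hence there is $x'\ne x$ near $a$ with $f(x')=f(x)$. Both $|x|$ and $|x'|$ are $O(\tau^{1/\alpha})$.

The pair $(u\circ f^n,y)$ is a coordinate system at $a$. Let $I$ be the segment from $x$ to $x'$ in these coordinates. It lies within $O(\tau^{1/\alpha})$ of $a$. On $I$ we have $u\circ f^n=\tau v$ and, by \eqref{e:flat},
\[
|y\circ f^n|=O(\tau^{n/\alpha})=o(\tau^b).
\]
So $f^n(I)\subseteq\cF(z(\tau))$ by \eqref{e:radius}. One component of $f^{-n}(\cF(z(\tau)))$ then contains two preimages of $z(\tau)$, contrary to Lemma~\ref{l:flower}. Thus $E=Z$, and $\kappa(V)=m$.

\smallskip\emph{Step 3: maximality.}
Let $W\ni a$ be a periodic variety with $\kappa(W)=\kappa(a)$. We may assume that it is invariant. Each point of $W$ near $a$ has the same index as $a$, so it is the only point of its fiber near $a$. Hence $\beta\circ f=\id$ on the germ $(W,a)$, where $\beta$ is the barycenter at $a$.

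The endomorphism $f^*$ of the Noetherian ring $\cO_{W,a}$ is therefore surjective, and so it is an automorphism. By \eqref{e:flat}, the components of $y|_W$ lie in $\bigcap_n\fm^n=0$. Thus $(W,a)\subseteq Z$ and $W\subseteq V$. Taking $W=V$ gives $(V,a)=Z$. So $V(a)=V$ has all three properties.
\end{proof}

\subsection{Finiteness and attraction}
By Lemma~\ref{l:periodic}, the regular part $Y^\circ$ of a periodic variety $Y$ always contains periodic points.

\begin{prop}\label{p:finite}
Let $Y$ be a periodic variety. All periodic points of $Y^\circ$ have the same core $V$, and it satisfies $Y\subseteq V$ and $\kappa(V)=\kappa(Y)$. If $Y$ is a core, then $V=Y$. There are only finitely many cores.
\end{prop}
\begin{proof}
Suppose that $a$ and $b$ are periodic, $b\in V(a)$, and $\kappa(b)=\kappa(a)$. Theorem~\ref{t:core}(iii) at $b$ gives $V(a)\subseteq V(b)$. Then $a\in V(b)$, and the same statement at $a$ gives $V(a)=V(b)$.

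By Proposition~\ref{p:regular}, each periodic $b\in Y^\circ$ has $\kappa(b)=\kappa(Y)$. Hence $Y\subseteq V(b)$. With the preceding paragraph, this proves all but the last assertion.

For finiteness, we show by induction on $\dim Y$ that the periodic points of $Y$ have finitely many cores. Those in $Y^\circ$ have one core. By Lemma~\ref{l:eventual}, those in $\Sigma_Y$ lie on finitely many periodic varieties of smaller dimension. Now take $Y=\PP^k$.
\end{proof}

\begin{prop}\label{p:attract}
Let $V$ be a core with $f^p(V)=V$. Then $\dist(f^{pn}(x),V)\le C\dist(x,V)^2$ on $\PP^k$ for some $n$ and $C$. Moreover, $V(b)\subseteq V$ for every periodic point $b\in V$.
\end{prop}
\begin{proof}
We may assume that $p=1$ and $V\ne\PP^k$. For $x\in V\cap f^{-n}(V^\circ)$, the derivative $Df^n(x)$ induces a map $\nu_n(x)$ between the normal spaces to $V$. It has its maximal rank $\rho_n$ on a non-empty Zariski open set $O_n\subseteq V^\circ$. The sequence $(\rho_n)$ is non-increasing, so we can fix $n$ with $\rho_{2n}=\rho_n$.

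By Lemma~\ref{l:periodic}, there is a periodic point $a$ whose cycle lies in $O_n\cap O_{2n}$. Along this cycle, each $\nu_n(f^n(x))$ maps the image of $\nu_n(x)$ isomorphically onto its own image. So $\nu_{jn}(a)$ has rank $\rho_n$ for every $j$. However, $V=V(a)$ by Proposition~\ref{p:finite}, and Theorem~\ref{t:core}(i) gives $\nu_{jn}(a)=0$ for large $j$. Hence $\rho_n=0$.

Let $\mathcal I$ be the ideal sheaf of $V$. Since $V^\circ$ is smooth, we have shown that $(f^n)^*\mathcal I\subseteq\mathcal I^2$ at the points of $V\cap f^{-n}(V^\circ)$. Let $P$ be a homogeneous polynomial vanishing on $V$. By iteration, $P\circ F^{jn}$ vanishes to order at least $2^j$ on a dense subset of $V$. Vanishing of derivatives is a closed condition, so
\begin{equation}\label{e:order}
P\circ F^{jn}\text{ vanishes to order at least }2^j\text{ at every point of }V.
\end{equation}
Apply this to finitely many forms defining $V$. Taylor's formula and Lemma~\ref{l:loj}(i) give
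\[
\dist(f^{jn}(x),V)^\alpha\le C_j\dist(x,V)^{2^j},
\]
with $\alpha$ independent of $j$. Choosing $2^j\ge2\alpha$ proves the first assertion.

Let $b\in V$ be periodic, and let $j$ be a multiple of its period. Then $f^{jn}$ is an automorphism of the smooth germ $(V(b),b)$. By \eqref{e:order}, the restriction of $P$ to this germ has order at least $2^j$. As $j$ can be arbitrarily large, $P$ vanishes on $V(b)$.
\end{proof}

\section{Finite forward index and expansion}\label{s:exp}

Until Subsection~\ref{ss:main}, we replace $f$ by an iterate under which all cores are invariant. By Proposition~\ref{p:attract}, the basin $\cB(V)$ of a core is open, and the convergence to $V$ is locally uniform in it. Orbits that start close enough to $V$ remain in any prescribed neighborhood of $V$. Put
\[
\Lambda(V)=V\smallsetminus\bigcup\{\cB(W):W\subsetneq V\text{ is a core}\}.
\]
This set is compact, and a point of $V$ belongs to it if and only if its image does. The goal of the section is the following theorem.

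\begin{theorem}\label{t:exp}
For each core $V$, we have $J(V)=\Lambda(V)$, and $f|_V$ is expanding along this set.
\end{theorem}

\subsection{Relative finite forward index}

\begin{lemma}\label{l:partition}
If $V$ and $V'$ are cores and $\Lambda(V)$ meets $V'$, then $V\subseteq V'$. In particular, the sets $\Lambda(V)$ are pairwise disjoint. If $V$ is a minimal core with $x\in\cB(V)$, then $L(x)\subseteq\Lambda(V)$. Each periodic point $a$ lies in $\Lambda(V(a))$.
\end{lemma}
\begin{proof}
Let $z\in\Lambda(V)\cap V'$. By Lemma~\ref{l:eventual}, an iterate of $z$ lies on a periodic variety $Y\subseteq V\cap V'$. For a periodic $b\in Y^\circ$, Propositions~\ref{p:finite} and~\ref{p:attract} give $Y\subseteq V(b)\subseteq V\cap V'$. Since $z\in\Lambda(V)$, we must have $V(b)=V$.

For the third assertion, $L(x)$ lies in $V$ and cannot meet an open basin $\cB(W)$ that does not contain $x$. Finally, if a periodic point $a$ lies in $\cB(W)$, then $a\in W$ and $V(a)\subseteq W$.
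\end{proof}

The next estimate is the counterpart of the finite forward index property in \cite[Subsection~5.3]{LPZ25}.

\begin{prop}\label{p:ffi}
For each core $V$ there is $C$ such that $i(x,f^n)\le C\kappa(V)^n$ for all $x\in\Lambda(V)$ and $n\ge0$.
\end{prop}
\begin{proof}
We prove the bound on $Y\cap\Lambda(V)$ for each periodic variety $Y\subseteq V$, by induction on $\dim Y$. The case $Y=V$ is the proposition. Omitting a bounded number of steps of an orbit changes the index by a bounded factor.

We may assume that $Y$ meets $\Lambda(V)$. For a periodic $b\in Y^\circ$ we have $Y\subseteq V(b)\subseteq V$, so $V(b)=V$ and $\kappa(Y)=\kappa(V)$. Let $f^p(Y)=Y$. By Proposition~\ref{p:regular}, each step of $f^p|_Y$ that ends in $Y^\circ$ has index $\kappa(V)^p$. Once an orbit enters $\Sigma_Y$, it stays there. By Lemma~\ref{l:eventual}, after boundedly many further steps it lies on one of finitely many periodic varieties of smaller dimension. There the induction hypothesis applies.
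\end{proof}

\subsection{Conical points}\label{ss:conical}
Theorem~\ref{t:exp} is trivial for a core that is a point. Let $V$ be a core of dimension $q\ge1$, and let $z\in\Lambda(V)$. Choose affine coordinates $(t,t')\in\C^q\times\C^{k-q}$ centered at $z$, and a product $U=B\times B'$ of balls centered at the origin, such that
\[
\overline U\subseteq\cF(z),\qquad V\cap(\overline B\times\partial B')=\emptyset,\qquad V\cap(\{0\}\times B')=\{z\}.
\]
We call $U$ a \emph{box} at $z$, and we put $U_r=rB\times B'$ for $0<r\le1$. The projection $t\colon V\cap U\to B$ is an analytic cover (see the appendix), of some degree $e_0$.

Let $\cG$ be a small coordinate ball about the identity in $\mathrm{PGL}_{k+1}(\C)$. We choose it so that, for all $\gamma\in\cG$, the translate $\gamma(V)$ lies in $\cB(V)$ and its forward orbit avoids $\overline B\times\partial B'$. For a component $\widetilde U$ of $f^{-n}(\cF(z))$, define
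\begin{gather*}
\Gamma=\{(\gamma,v)\in\cG\times V:\gamma v\in\widetilde U,\ f^n(\gamma v)\in U\},\\
\pi\colon\Gamma\to\cG\times B,\qquad\pi(\gamma,v)=\bigl(\gamma,\,t(f^n(\gamma v))\bigr).
\end{gather*}

\begin{prop}\label{p:conical}
There is $e$, independent of $n$ and $\widetilde U$, such that the following hold.
\begin{enumerate}
\item If $\Gamma\ne\emptyset$, then $\pi$ is an analytic cover of degree at most $e$. Its fiber over $(\id,0)$ is one point $(\id,x_0)$, and $x_0\in\Lambda(V)$.
\item For $\gamma_0\in\cG$ and $\epsilon>0$, there is a neighborhood $O$ of $(\gamma_0,0)$, independent of $n$ and $\widetilde U$, such that $\diam\{\gamma v:(\gamma,v)\in E\}<\epsilon$ for every connected $E\subseteq\pi^{-1}(O)$.
\item If $\varphi$ is a non-constant disc in $\gamma_0(V)$, where $\gamma_0\in\cG$, then no subsequence of $(f^n\circ\varphi)$ converges to the constant $z$.
\end{enumerate}
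\end{prop}
\begin{proof}
(i) The set $\Gamma$ is open in $\cG\times V$. Suppose that $\pi(\gamma_l,v_l)$ converges in $\cG\times B$ and $(\gamma_l,v_l)\to(\gamma,v)$. Then $f^n(\gamma v)\in B\times\overline{B'}$, and the choice of $\cG$ forces $f^n(\gamma v)\in U$. Since $\widetilde U$ is closed in $f^{-n}(\cF(z))$, we also have $\gamma v\in\widetilde U$. So $\pi$ is proper. The section $\sigma$ of Lemma~\ref{l:flower} embeds its compact fibers in $\C^{k+1}$, so they are finite. Thus $\pi$ is an analytic cover, and in particular it is onto.

The fiber over $(\id,0)$ corresponds to $V\cap\widetilde U\cap f^{-n}(z)$. Hence the unique preimage $x_0$ of $z$ in $\widetilde U$ lies in $V$, and therefore in $\Lambda(V)$. By Lemma~\ref{l:flower} and Proposition~\ref{p:ffi}, the degree of $f^n|_{\widetilde U}$ is at most $C\kappa(V)^n$.

For generic $t_0\in B$, the set $V\cap(\{t_0\}\times B')$ consists of $e_0$ points of $V^\circ$ at which $t$ is a local coordinate on $V$. By Proposition~\ref{p:regular}, $\pi$ is a local biholomorphism at each point over $(\id,t_0)$. So its degree is the cardinality of this fiber. Each of the $e_0$ points has at most $C$ preimages in $V\cap\widetilde U$, because each such preimage has index $\kappa(V)^n$. The degree of $\pi$ is thus at most $Ce_0$.

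(ii) By \eqref{e:section}, the maps $(\gamma,v)\mapsto\sigma(\gamma v)$ take values in one compact subset of $\C^{k+1}\smallsetminus\{0\}$. Apply Lemma~\ref{l:cover}(ii).

(iii) Otherwise, along the subsequence, the connected set $\varphi(\frac12\D)$ eventually lies in one component $\widetilde U$, and its image under $f^n$ tends to $z$. By (ii), it has diameter $0$.
\end{proof}

\subsection{Expansion}

\begin{lemma}\label{l:nodisc}
Every Fatou disc $\varphi$ in $V$ with $\varphi(0)\in\Lambda(V)$ is constant.
\end{lemma}
\begin{proof}
Suppose not. Among all non-constant such discs $\varphi$, and all periodic varieties $Y\subseteq V$ containing them, choose a pair with $\dim Y$ minimal. Let $f^p(Y)=Y$, and take a limit $\chi=\lim f^{pn_l}\circ\varphi$ with $n_{l+1}-n_l\to\infty$. Then $\chi$ is a Fatou disc in $Y$ centered in $\Lambda(V)$. It is non-constant, by Proposition~\ref{p:conical}(iii) at $z=\chi(0)$.

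If $\chi(\D)\subseteq\Sigma_Y$, then by Lemma~\ref{l:eventual} an iterate of $\chi$ lies in a periodic variety of smaller dimension. This contradicts minimality. So $\chi$ meets $Y^\circ$. But this contradicts Lemma~\ref{l:recurrent}, applied to $f^p$ with $\chi_l=f^{pn_l}\circ\varphi$ and $m_l=n_{l+1}-n_l$.
\end{proof}

\begin{prop}\label{p:shrink}
Let $U$ be a box at $z\in\Lambda(V)$. The diameters of the sets $V\cap\widetilde U\cap f^{-n}(U_{1/2})$ tend to $0$ as $n\to\infty$, uniformly over the components $\widetilde U$ of $f^{-n}(\cF(z))$.
\end{prop}
\begin{proof}
Take any sequence of non-empty such sets with $n\to\infty$. By Proposition~\ref{p:conical}(i), the maps $t\circ f^n\colon V\cap\widetilde U\cap f^{-n}(U)\to B$ are analytic covers of degree at most $e$. Together with the sections $\sigma$, they define uniformly bounded multivalued holomorphic maps on $B$. By Lemma~\ref{l:cover}, a subsequence converges to a multivalued map $\Phi$. It suffices to show that $\Phi$ takes only one value.

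The values of $\Phi$ lie over $V$, and by \eqref{e:section} they lie in $H$. At $0$ there is a single value $w_0$, and $[w_0]\in\Lambda(V)$. Each irreducible component of the graph of $\Phi$ maps onto $B$, so it passes through $(0,w_0)$. Suppose that the projection to $\C^{k+1}$ is non-constant on one component. Then it is non-constant on some curve germ in that component through $(0,w_0)$. This gives a non-constant disc in $H$ centered at $w_0$. Its image in $V$ is non-constant too, since $H$ meets lines in circles. This contradicts Lemma~\ref{l:nodisc}.
\end{proof}

Since $V$ may be singular, we shall need positivity of $\mu_V$ on each local branch.

\begin{prop}\label{p:mass}
We have $J(V)\subseteq\Lambda(V)$. If $O\subseteq\PP^k$ is open and $X$ is an irreducible component of $V\cap O$ that meets $\Lambda(V)$, then $\mu_V(X)>0$.
\end{prop}
\begin{proof}
Almost every point is recurrent, and a recurrent point of $\cB(W)$ lies in $W$. For a core $W\subsetneq V$, this gives $\mu_V(\cB(W))=\mu_V(W)=0$. The first assertion follows.

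Fix $z_*\in J(V)\cap V^\circ$. By Proposition~\ref{p:shrink}, all limits of inverse branches near $z_*$ are constant. Cover a path in $V^\circ$ ending at $z_*$ by a chain of balls. Normality and the identity theorem then show that its lifts under $f^n|_V$ have diameters tending uniformly to $0$.

Let $x\in X\cap\Lambda(V)$, and let $U$ be a box at a point of $L(x)$. Choose $t_0\in\frac12B$ such that the finite set $S=V\cap(\{t_0\}\times B')$ lies in $V^\circ$. Join each point of $S$ to $z_*$ by a path in $V^\circ$.

Take a large $n$ with $f^n(x)\in U_{1/2}$, and let $P=V\cap\widetilde U\cap f^{-n}(U_{1/2})$ contain $x$. By Proposition~\ref{p:shrink}, $P\subseteq O$. So $P\cap X$ is a non-empty closed analytic subset of $P$ of pure dimension $q$, and $t\circ f^n$ maps it onto $\frac12B$. It therefore contains a preimage of a point of $S$. Lift the corresponding path from this preimage. For large $n$, the lift lies in $V^\circ\cap O$, and hence in $X$. Its endpoint is a preimage of $z_*$, so it belongs to $J(V)$. As $X$ is a neighborhood of this endpoint in $V$, we get $\mu_V(X)>0$.
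\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exp}]
Proposition~\ref{p:mass} gives $J(V)=\Lambda(V)$. Cover this compact set by finitely many sets $V\cap U_{1/2}$, and apply Proposition~\ref{p:shrink}.
\end{proof}

\section{Julia sets and Fatou germs}\label{s:julia}

We now pass from the cores to their basins. Theorem~\ref{tB} will follow from the next statement.

\begin{theorem}\label{t:stable}
Let $V$ be a core of dimension $q$, and suppose that $L(x)\subseteq\Lambda(V)$. Then $x\in J_q\smallsetminus J_{q+1}$, and the largest dimension of a Fatou germ at $x$ is $k-q$.
\end{theorem}

\subsection{Basins of cores}
We begin with a standard property of attracting sets.

\begin{lemma}\label{l:basin}
If $V$ is a core of dimension $q$, then $\cB(V)\cap J_{q+1}=\emptyset$.
\end{lemma}
\begin{proof}
We may assume $q<k$. Some linear subspace of codimension $q+1$ misses $V$. Averaging its small translates gives a smooth closed form $\theta$ that vanishes near $V$ and is cohomologous to $\omega^{q+1}$. Write $\theta=\omega^{q+1}+dd^c\eta$ with $\eta$ smooth. The mass of $(f^n)^*\eta$ is $O(d^{qn})$, so $d^{-(q+1)n}(f^n)^*\theta\to T^{q+1}$. On each compact subset of $\cB(V)$, these forms vanish for large $n$.
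\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:stable}]
By Lemma~\ref{l:basin}, $x\notin J_{q+1}$. If $q=0$, then $x$ lies in the basin of an attracting point, and we are done. Let $q\ge1$.

\smallskip\emph{Step 1: coordinates made of translates of $V$.}
Choose $z\in L(x)$, and take $U$ and $\cG$ as in Subsection~\ref{ss:conical}. Since $f$ is finite and open, images and preimages of Fatou germs are Fatou germs of the same dimension. Also $f^{-1}(J_q)=J_q$. So we may replace $x$ by an iterate, and assume that it lies in the open neighborhood $\cG\cdot V$ of $V$.

The open set $\{\gamma^{-1}x:\gamma\in\cG\}$ meets $V$, and hence $V^\circ$. Write $x=\gamma_0v_0$ with $\gamma_0\in\cG$ and $v_0\in V^\circ$. Compose $\gamma_0$ with translations of an affine chart in directions transverse to $\gamma_0(V)$ at $x$. This gives a holomorphic family $\gamma_s\in\cG$, with $s$ in a ball $S\subseteq\C^{k-q}$ about $0$. For a small $S$ and a small neighborhood $D$ of $v_0$ in $V^\circ$, the map $(s,v)\mapsto\gamma_sv$ is a biholomorphism from $S\times D$ onto a neighborhood of $x$. We identify these two sets. They can be taken arbitrarily small.

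Let $f^{n_l}(x)\to z$, and let $\widetilde U_l$ be the component of $f^{-n_l}(\cF(z))$ containing $x$. For $0<r<1$ and large $l$, let $R_l$ be the component containing $(0,v_0)$ of
\[
\{(s,v)\in rS\times V:\gamma_sv\in\widetilde U_l,\ f^{n_l}(\gamma_sv)\in U_r\}.
\]
By Proposition~\ref{p:conical}(ii), we can fix $r$ so small that all $R_l$ lie in one compact subset of $S\times D$. By Proposition~\ref{p:conical}(i),
\begin{equation}\label{e:R}
(s,\,t\circ f^{n_l})\colon R_l\to rS\times rB
\end{equation}
is an analytic cover of degree at most $e$.

\smallskip\emph{Step 2: $x\in J_q$.}
Otherwise, we may choose $S\times D$ so that $T^q=0$ on it. By Lemma~\ref{l:currents}(i), the measure $T^q$ formed on the leaf $\{0\}\times D$ vanishes too. Let $X_l$ be the cycle obtained by pushing $R_l\cap\{s=0\}$ forward by $f^{n_l}$. It is the graph of a multivalued holomorphic map from $rB$ to $B'$ with at most $e$ values. Since $(f^{n_l})^*T=d^{n_l}T$ and lower-dimensional analytic sets carry no mass, we have $T^q\wedge[X_l]=0$.

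By Lemma~\ref{l:cover}, a subsequence of $(X_l)$ converges to the graph $X$ of a multivalued map on $rB$. Since $f^n(\gamma_0(V))$ converges uniformly to $V$, the support of $X$ is a non-empty union of irreducible components of $V\cap U_r$. Each of these maps onto $rB$, so it contains $z$. Lemma~\ref{l:currents}(ii) gives $T^q\wedge[X]=0$, contrary to Proposition~\ref{p:mass}.

\smallskip\emph{Step 3: a Fatou germ of dimension $k-q$.}
The covers \eqref{e:R} and the sections $\sigma_l$ of Lemma~\ref{l:flower} define uniformly bounded multivalued maps $\Phi_l$ on $rS\times rB$. Pass to a subsequence with $\Phi_l\to\Phi$ and $\sigma_l(x)\to w_0$. By \eqref{e:section}, the values of $\Phi$ lie in $H$. Let $Y$ be the graph of $s\mapsto\Phi(s,0)$. It has pure dimension $k-q$, and it contains $(0,w_0)$ because $t(f^{n_l}(x))\to0$.

The map $(s,w)\mapsto[w]$ on $Y$ is Fatou by Lemma~\ref{l:ueda}(i). It has finite fibers, since $[w]$ lies in the leaf $\{s\}\times D$. So it maps a neighborhood of $(0,w_0)$ properly onto a local analytic set of dimension $k-q$ through $x$. Equicontinuity of the iterates descends under a proper surjection. This set therefore defines a Fatou germ.

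\smallskip\emph{Step 4: no larger Fatou germ.}
A Fatou germ at $x$ of dimension greater than $k-q$ meets $\{0\}\times D$ in a germ of positive dimension. It thus contains a non-constant Fatou disc $\varphi$ in $\gamma_0(V)$ centered at $x$. A limit of $(f^{n_l}\circ\varphi)$ is a Fatou disc in $V$ centered at $z$. By Lemma~\ref{l:nodisc}, it is the constant $z$. This contradicts Proposition~\ref{p:conical}(iii).
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:main}
We return to the original map $f$. Let $\cV$ be the family of cores. It is finite by Proposition~\ref{p:finite}, and that proposition with $Y=\PP^k$ shows that $\PP^k\in\cV$. The preceding results apply to any iterate $f^p$ that fixes every core.

\begin{proof}[Proof of Theorem~\ref{tA}]
Part (i) is Proposition~\ref{p:attract}, and (ii) is Theorem~\ref{t:exp}. Part (iii) then follows from Lemma~\ref{l:partition}.

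By Lemma~\ref{l:periodic}, each $J(V)$ lies in the closure of the periodic points, which lies in $\Omega(f)$. Conversely, let $x\in\Omega(f)$, and let $V$ be a minimal core with $x\in\cB(V)$. Under $f$, a neighborhood of $x$ converges uniformly to the cycle of $V$. So $x$ belongs to a member $V'$ of that cycle. Its $f^p$-orbit stays in $V'$ and accumulates on $\Lambda(V)$. Lemma~\ref{l:partition} gives $V\subseteq V'$, and so $V=V'$ by dimension. By the minimality of $V$, we have $x\in\Lambda(V)=J(V)$. This proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tB}]
The maps $f$ and $f^p$ have the same Julia sets and the same Fatou germs. Theorem~\ref{t:stable} shows that (ii) implies (i) and (iii). Each point satisfies (ii) for exactly one $q$, and it satisfies each of (i) and (iii) for at most one $q$. The converse implications follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tC}]
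Only the last assertion goes beyond Theorem~\ref{t:core}. If $a$ is a super-saddle point in $\PP^2$, then $V(a)$ is a periodic curve with $\kappa(V(a))=\kappa(a)>1$. By multiplicativity of the index, some curve in its cycle is contained in $C_f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cD}]
By Theorem~\ref{t:core}(i), condition (i) says that $\PP^k$ is the only core. In that case, take $p=1$. Then (ii)--(v) follow from Proposition~\ref{p:ffi} and Theorems~\ref{tA} and~\ref{tB}.

If (i) fails, the indices along a critical cycle are unbounded, and there is a core $V\ne\PP^k$. Theorem~\ref{tB}, applied at a point of $J(V)$, shows that (iv) and (v) fail. An expanding branched cover of $\PP^k$ is topologically exact, that is, some iterate maps any given non-empty open set onto the whole space \cite[Subsection~3.3]{LPZ25}. Since orbits starting near $V$ stay near $V$, (iii) fails too.
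\end{proof}

\appendix
\section{Standard facts of analytic geometry}

\subsection{Analytic covers}
An \emph{analytic cover} of a domain $\Omega\subseteq\C^m$ is a proper holomorphic map $\pi\colon\Gamma\to\Omega$ with finite fibers, where $\Gamma$ is a non-empty reduced complex space of pure dimension $m$. It is open and onto. Its fibers, counted with multiplicity, all have the same cardinality $e$, called the degree.

Let $\sigma\colon\Gamma\to\C^N$ be holomorphic. The unordered $e$-tuple $\Phi(t)=\sigma(\pi^{-1}(t))$ is an \emph{$e$-valued holomorphic map}: every symmetric polynomial in its entries is holomorphic in $t$. The graph of an $e$-valued holomorphic map is an analytic cover of $\Omega$. If a sequence of such maps converges, then their graphs, counted with multiplicity, converge as currents. See \cite{Ch89} for these facts.

\begin{lemma}\label{l:cover}
Fix $\Omega$, $N$, $e$, and $M$.
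\begin{enumerate}
\item A sequence of multivalued holomorphic maps $\Omega\to\C^N$, bounded by $M$ and with at most $e$ values, has a convergent subsequence.
\item For $t_0\in\Omega$ and $\epsilon>0$, there is a neighborhood $O$ of $t_0$ with the following property. If $\pi$ has degree at most $e$, $|\sigma|\le M$, and $E\subseteq\pi^{-1}(O)$ is connected, then $\diam\sigma(E)<\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Finitely many symmetric polynomials embed a symmetric power of $\C^N$ as a closed subset of an affine space. So (i) follows from Montel's theorem. By the resulting equicontinuity, we can choose $O$ so that $\sigma(\pi^{-1}(O))$ always lies in a union of $e$ balls of radius $\epsilon/(3e)$. This gives (ii).
\end{proof}

\subsection{Currents}
The next lemma belongs to Bedford--Taylor theory; see \cite[Chapter~III, \S3]{De}.

\begin{lemma}\label{l:currents}
Let $u$ be a continuous plurisubharmonic function.
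\begin{enumerate}
\item If $(dd^cu)^q=0$ on a product $S\times D$ with $\dim D=q$, then $(dd^cu(s,\cdot))^q=0$ on $D$ for every $s\in S$.
\item If positive closed currents $R_l$ converge to $R$, then $(dd^cu)^q\wedge R_l\to(dd^cu)^q\wedge R$.
\end{enumerate}
\end{lemma}

For (i), smoothing and Fubini's theorem give the conclusion for almost every $s$. The measures depend continuously on $s$, so it holds for every $s$.

\subsection{Inequalities}
Parts (i) and (ii) below are forms of the \L ojasiewicz inequality \cite[Section~2.6]{BCR98}. Part (iii) is from \cite[Th\'eor\`eme~2.1]{LT08}.

\begin{lemma}\label{l:loj}
\begin{enumerate}
\item Let $g$ and $h$ be continuous semialgebraic functions on a compact semialgebraic set, with $g^{-1}(0)\subseteq h^{-1}(0)$. Then $|h|^\alpha\le C|g|$ for some $\alpha\ge1$ and $C$.
\item A positive semialgebraic function of $\tau\in(0,\tau_0)$ is at least $\tau^b$ for some $b>0$ and all small $\tau$.
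\item Let $g,g_1,\dots,g_s$ be holomorphic functions on a reduced analytic germ. If $|g|\le C\max_j|g_j|$, then $g$ is integral over the ideal $(g_1,\dots,g_s)$.
\end{enumerate}
\end{lemma}

\end{document}
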